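\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}\newcommand{\PP}{\mathbf{P}^{1}}
\newcommand{\F}{\mathcal{F}}\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}\newcommand{\LL}{\mathcal{L}}
\newcommand{\h}{\mathfrak{h}}\newcommand{\g}{\mathfrak{g}}
\newcommand{\as}{\mathfrak{a}^{*}}\newcommand{\e}{\mathbf{e}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title{Algebras of invariant differential operators on homogeneous
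spaces of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact homogeneous space of complexity one, that is, a
space with one missing label. We determine the algebra $\Diff(M)$ of
invariant differential operators for every such $M$. It is governed by
a root system of type $A$, $D$ or $E$, and it has three generators and
four relations of a universal form over its centre. We prove a
noncommutative Harish-Chandra isomorphism: after an extension of the
centre, $\Diff(M)$ is an explicit algebra of ordinary differential
operators with three singular points, whose exponents are affine
functions of the highest weight. Every nonzero multiplicity in
$L^{2}(M)$ is a value of a root. The least order of a noncentral
invariant operator is $1,2,3,4$ or $6$, and any symmetric such operator
of this order resolves all multiplicities. The chain
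$\SO(7)\supset G_{2}$ has type $E_{7}$ and the Berger space has type
$E_{8}$.
\end{abstract}

Keywords: invariant differential operators, complexity, Kleinian
singularities, missing label problem

Mathematical Subject Classification: 16S32, 43A85, 22F30, 14M17.

\section{Introduction}\label{intro}

Let $M=G/K$ be a homogeneous space of a compact connected Lie group. The
algebra $\Diff(M)$ of $G$-invariant differential operators contains all
invariant differential Hamiltonians on $M$, together with the operators
available for labelling their eigenstates. Its deviation from
commutativity is measured by an integer $c\geqslant0$, the {\it
complexity} of $M$, which physicists call the number of missing labels.

For $c=0$ the algebra is commutative. It was described by Harish-Chandra
for symmetric spaces and by Knop \cite{Kn94} in general. For $c>0$
Knop's theorem gives the centre, but generators and relations have been
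computed one space or one family at a time. Shchepetilov \cite{Sh} did
this for unit sphere bundles over two-point homogeneous spaces, in view
of the two-body problem, and he pointed out how few noncommutative
examples were known. We consider the first general case of this problem:
{\it to describe $\Diff(M)$ for all spaces of complexity one}.

These spaces are classified in \cite{Pa92}, \cite{AP}, \cite{AC},
although we shall not use the classification. They include the unit
sphere bundle over $\mathbf{S}^{n}$, the Berger space $\SO(5)/\SO(3)$,
and the spaces behind several classical problems of spectroscopy: the
recoupling of three spins, tensor products for $\SU(3)$, and the chains
$\SU(3)\supset\SO(3)$ and $\SO(7)\supset G_{2}$.

Several cases have been studied in detail. The constructions of Etingof,
Loktev, Oblomkov and Rybnikov \cite{ELOR} relate the spaces
$\SU(2)^{4}/\SU(2)$ and $\SU(3)^{3}/\SU(3)$ to quantizations of the
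Kleinian singularities $D_{4}$ and $E_{6}$. For the second space,
Cramp\'e, Poulain d'Andecy and Vinet found by calculation an unexpected
symmetry of the relations under the Weyl group of $E_{6}$ \cite{CPV1},
and they gave tridiagonal matrices for the labelling operators
\cite{CPV2}. See also \cite{CSV} for $\SU(3)\supset\SO(3)$ and
\cite{FLZ} for the quotient of $\mathrm{SL}_{3}$ by a maximal torus. On
the level of symbols, Panyushev \cite{Pa24} verified for two of the
classification lists that the invariants have at most one relation.

We show that the features seen in these examples are general. To each
space $M$ of complexity one we attach a root system $\Delta$ of type
$A$, $D$ or $E$, which may be much larger than that of $G$, and we prove
the following.
\begin{enumerate}
\item $\Diff(M)$ is obtained from the universal quantization of the
Kleinian singularity of type $\Delta$ by a change of the centre. This
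gives its generators and relations (Theorem \ref{T1}).
\item The parameters of this quantization are affine functions of the
highest weight. They identify $\Diff(M)$, after an extension of the
centre, with an algebra of ordinary differential operators with
prescribed exponents (Theorem \ref{T2}).
\item Multiplicities are values of roots, and one operator of order
$1,2,3,4$ or $6$ supplies the missing label in all representations
(Theorem \ref{T3}).
\end{enumerate}
The proofs rest on results of Knop \cite{Kn90}, \cite{Kn94}, Losev
\cite{Lo1}, \cite{Lo2}, and Crawley-Boevey and Holland \cite{CBH}, which
are stated where needed. Nothing is claimed for $c\geqslant2$. In
particular, we do not settle the conjecture on complete commutative
families of invariants \cite{BJ}, \cite{Pa24}.

The plan is as follows. Section \ref{inv} collects the known facts on
$\Diff(M)$, and section \ref{symb} determines its symbols modulo the
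centre. Section \ref{model} constructs the model algebras and their
modules. The three theorems are proved in sections \ref{rel}, \ref{HC}
and \ref{label}. Examples are computed in section \ref{ex}, and section
\ref{two} returns to the two-body problem. The appendix contains a lemma
on algebraic functions.

\section{Invariant differential operators on homogeneous spaces}
\label{inv}

Let $G$ be a compact connected Lie group and $K$ a closed subgroup, not
necessarily connected. All operators have complex coefficients, and $\g$
is the Lie algebra of the complexification $G_{\C}$. The variety
$X=G_{\C}/K_{\C}$ is smooth and affine, and $\Diff(M)$ is the algebra of
invariant algebraic differential operators on it. The filtration by
order gives
$$
P:=\gr\Diff(M)=\C[T^{*}X]^{G_{\C}},
$$
a Poisson algebra with the bracket of degree $-1$.

Fix a Borel subgroup $B\subset G_{\C}$. Let $\M_{\chi}\subset\C[X]$ be
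the space of $B$-eigenfunctions of weight $\chi$. Its dimension is the
multiplicity of the irreducible representation $V_{\chi}$ in $L^{2}(M)$.
The weights with $\M_{\chi}\ne0$ form a monoid $\Lambda$. It is Zariski
dense in its complex span $\as$, and $r=\dim\as$ is the {\it rank} of
$M$. For $\chi\in\Lambda$ the $\Diff(M)$-module
$\M_{\chi}\cong(V_{\chi}^{*})^{K}$ is simple, because $U(\g)^{K}$ maps
onto $\End_{K}V_{\chi}^{*}$.

The {\it complexity} $c$ is the transcendence degree of $\C(X)^{B}$.
Every rational $B$-eigenfunction on $X$ is a quotient of two regular
ones. Hence $c>0$ if and only if some multiplicity exceeds one.

\begin{proposition}[\cite{Kn90}, \cite{Kn94}, \cite{Lo1}]\label{known}
Let $Z$ be the centre of $\Diff(M)$.
\begin{enumerate}
\item The algebra $P$ has dimension $2c+r$.
\item The algebra $\gr Z$ is the integral closure in $P$ of the algebra
of symbols of Casimir operators. It is polynomial in $r$ variables, and
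$P$ is free over it.
\item The quotient $R=P/(\gr Z)_{+}P$ is a normal domain.
\end{enumerate}
\end{proposition}
The first two assertions are Knop's. The third is Theorem 1.4 of
\cite{Lo1} for the cotangent bundle of a smooth affine variety.

\begin{remark}
Let $K$ be a compact subgroup of a connected linear real reductive
group. Replacing this group by a compact form of its complexification
that contains $K$ does not change the algebra of invariant operators. So
our description of $\Diff(M)$ also covers these noncompact Riemannian
spaces.
\end{remark}

From now on $c=1$, so that $\dim R=2$.

\section{The algebra of symbols}\label{symb}

Let $\e=(e_{0},e_{1},e_{\infty})$ be positive integers with
$\sum 1/e_{i}>1$, and let $(t,\xi)$ be canonical coordinates on
$T^{*}\PP$. Denote by $\LL_{k}$ the sheaf of symbols $f(t)\xi^{k}$ on
$\PP$ which vanish at each point $i=0,1,\infty$ to order at least
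$k-\lfloor k/e_{i}\rfloor$. Since
$\lfloor k/e\rfloor\geqslant(k+1)/e-1$, we have
\begin{equation}\label{deg}
\deg\LL_{k}=-k+\sum_{i}\lfloor k/e_{i}\rfloor\geqslant-1 .
\end{equation}
Put $S(\e)=\bigoplus_{k\geqslant0}H^{0}(\PP,\LL_{k})$. Its elements are
the symbols that remain regular after extracting the $e_{i}$-th root of
a local coordinate at $i$. Hence $S(\e)$ is a Poisson algebra.

If $\e=(p,1,q)$, then $S(\e)$ is generated by $t\xi$, $t^{-1}(t\xi)^{p}$
and $t(t\xi)^{q}$. If all $e_{i}>1$, these numbers are the branching
indices of a quotient map $\PP\to\PP/\bar\Gamma$ by a polyhedral group.
Then $S(\e)=\C[x,y]^{\Gamma}$, where $\Gamma$ is the corresponding
binary group and degrees are halved. In all cases $\Spec S(\e)$ is a
Kleinian singularity, so $S(\e)$ has three generators and one relation.
We number the points as in the following table, in which $m\geqslant2$.
\begin{center}
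\begin{tabular}{c|ccccc}
$\e$&$(p,1,q)$&$(2,m,2)$&$(3,2,3)$&$(3,2,4)$&$(3,2,5)$\\ \hline
type $\Delta$&$A_{p+q-1}$&$D_{m+2}$&$E_{6}$&$E_{7}$&$E_{8}$\\
degrees of generators&$1,p,q$&$2,m,m+1$&$3,4,6$&$4,6,9$&$6,10,15$\\
least degree $d$&$1$&$2$&$3$&$4$&$6$
\end{tabular}
\end{center}
The Dynkin diagram of $\Delta$ is a star whose arms have $e_{i}-1$
vertices. We denote by $\h$ and $W$ its Cartan space and Weyl group, and
we put $\ell=\dim\h=\sum e_{i}-2$.

\begin{lemma}\label{nondeg}
The Poisson bracket of the cone $\Sigma=\Spec R$ is nonzero at every
point except the vertex.
\end{lemma}
\begin{proof}
Take $y\in T^{*}X$ with closed orbit lying over such a point. Its
stabilizer $G_{y}$ is reductive. Let $\Phi:T^{*}X\to\g^{*}\cong\g$ be
the moment map. The element $\Phi(y)$ is nilpotent by the definition of
$R$, and it lies in the reductive algebra $\g^{G_{y}}$. By the
Jacobson--Morozov theorem, $[h,\Phi(y)]=\Phi(y)$ for some
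$h\in\g^{G_{y}}$.

Let $v$ be the value at $y$ of the Euler field along the fibres minus
the field generated by $h$. It is fixed by $G_{y}$, and $d\Phi(v)=0$. So
the covector $\omega(v,\cdot)$, where $\omega$ is the symplectic form,
is fixed by $G_{y}$ and vanishes along the orbit. It defines an
invariant element of $I/I^{2}$, where $I$ is the ideal of the orbit. By
complete reducibility it equals $df(y)$ for some $f\in P$. Choose
$g\in P$ homogeneous of degree $k>0$ with $g(y)\ne0$. Then
$\{f,g\}(y)=\pm dg(v)=\pm kg(y)\neq0$.
\end{proof}

\begin{proposition}\label{klein}
The graded Poisson algebra $R$ is isomorphic to one of the $S(\e)$.
\end{proposition}
\begin{proof}
The normal conical surface $\Sigma$ is smooth outside the vertex. By
Lemma \ref{nondeg} it has there a nowhere vanishing $2$-form of degree
$1$. The field of fractions of $R$ contains elements $fg/\{f,g\}$ of
degree $1$. By Demazure's theorem \cite{De},
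$R=\bigoplus H^{0}(\mathcal{C},\lfloor kD\rfloor)$ for a smooth
projective curve $\mathcal{C}$ and a $\mathbb{Q}$-divisor $D$ of
positive degree. Let $e_{x}$ be the denominator of $D$ at $x$, and put
$D'=\sum(1-1/e_{x})x$. By \cite{Wa} (2.8 and 2.9), the canonical module
of $R$ is free with a generator of degree $1$ exactly when
$K_{\mathcal{C}}+D'+D$ is principal.

So we may take $D=-K_{\mathcal{C}}-D'$. Since $\deg D>0$, we get
$\mathcal{C}=\PP$ and $\sum(1-1/e_{x})<2$. Thus $R\cong S(\e)$ as a
graded algebra. The bracket of $S(\e)$ is that of $R$ multiplied by a
nonzero regular function of degree zero, that is, by a constant. A
dilation of the cone makes this constant equal to $1$.
\end{proof}

We call $\Delta$ the {\it type} of $M$. The number $d$ in the table is
the least order of a noncentral element of $\Diff(M)$. A noncentral
operator of order $d$ has a nonzero symbol in $R_{d}$.

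\section{The model: operators with three singular points}\label{model}

Let $Z'$ be a polynomial algebra with generators of positive degrees. A
{\it quantization of $S(\e)$ over $Z'$} is a filtered $Z'$-algebra whose
graded algebra is commutative and free over $Z'$, together with a graded
Poisson identification of its quotient by $Z'_{+}$ with $S(\e)$. By
Propositions \ref{known} and \ref{klein}, $\Diff(M)$ is a quantization
over $Z$.

Here we construct another one. The links between Kleinian singularities,
differential operators and Fuchsian systems behind this construction go
back to Crawley-Boevey \cite{CB1}, \cite{CB2}. We need a scalar version
and prove it in full.

\subsection{The algebras $\F(a)$}

Put $t_{0}=t$, $t_{1}=1-t$, $t_{\infty}=1/t$ and
$\theta_{i}=t_{i}\,d/dt_{i}$. Choose {\it exponents} $a=(a_{ij})$,
$1\leqslant j\leqslant e_{i}$, and put $p_{i}(s)=\prod_{j}(s-a_{ij})$. A
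differential operator with coefficients in $\C[t,t^{-1},(1-t)^{-1}]$ has
at each point $i$ an expansion
$\sum_{m\leqslant m_{0}}t_{i}^{-m}b_{m}(\theta_{i})$ with polynomials
$b_{m}$. Let $\F(a)$ consist of the operators such that, at all three
points,
\begin{equation}\label{cond}
p_{i}(s)p_{i}(s-1)\cdots p_{i}(s-m+1)\ \text{ divides }\ b_{m}(s)
\quad\text{for all }m\geqslant1 .
\end{equation}

Condition (\ref{cond}) describes the algebra generated by $\C[[t_{i}]]$,
$\theta_{i}$ and $\sigma_{i}=t_{i}^{-1}p_{i}(\theta_{i})$, so $\F(a)$ is
an algebra. The condition implies that the spaces
$t_{i}^{a_{ij}}\C[[t_{i}]]$ are preserved. The converse holds if the
exponents at $i$ are distinct modulo $\mathbb{Z}$.

Conjugation by $t^{u}(1-t)^{v}$ adds $u$, $v$ and $-u-v$ to the three
groups of exponents and does not change symbols. We consider exponents
up to these shifts. They then form an affine space $\mathfrak{E}$ of
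dimension $\ell$, on which one may normalize $a_{01}=a_{11}=0$.

\begin{proposition}\label{flat}
One has $\gr\F(a)=S(\e)$. If the exponents are regarded as variables of
degree $1$, the resulting algebra $\F$ is a quantization of $S(\e)$ over
$\C[\mathfrak{E}]$.
\end{proposition}
\begin{proof}
The conditions defining $\F(a)$ are local, so they define a sheaf on
$\PP$. For an operator of order $k$ they force $b_{m}=0$ when
$me_{i}>k$. Hence its symbol lies in $\LL_{k}$. Conversely, if
$k=me_{i}+l$ with $0\leqslant l<e_{i}$, the symbol of
$\sigma_{i}^{m}\theta_{i}^{l}$ generates $\LL_{k}$ at $i$. The quotients
of the order filtration are therefore the sheaves $\LL_{k}$. By
(\ref{deg}) they have no first cohomology, so global symbols lift.

For variable exponents apply this argument to the operators of total
degree at most $N$, where the total degree counts both $d/dt$ and the
$a_{ij}$. The operator $\sigma_{i}^{m}\theta_{i}^{l}$ has total degree
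$k$. So the quotients are now $\LL_{k}\otimes
\C[\mathfrak{E}]_{\leqslant N-k}$, and the assertion follows.
\end{proof}

\subsection{Type $A$}\label{typeA}

Let $\e=(p,1,q)$ and $a_{11}=0$. Then $\F(a)$ is generated by
$H=\theta_{0}$, $Y_{-}=\sigma_{0}$ and $Y_{+}=(-1)^{q}\sigma_{\infty}$,
and
\begin{equation}\label{gwa}
[H,Y_{\pm}]=\pm Y_{\pm},\qquad Y_{-}Y_{+}=b(H),\qquad
Y_{+}Y_{-}=b(H-1).
\end{equation}
Here $b(s)=\prod(s-\nu_{j})$, and $\nu_{1},\dots,\nu_{p+q}$ are the
numbers $a_{0j}-1$ and $-a_{\infty k}$. In this type we use the
remaining shift to make $\sum\nu_{j}=0$, which identifies $\mathfrak{E}$
with $\h$. Let $\W$ be the algebra over $\C[\h]^{W}$ defined by
(\ref{gwa}); these algebras were studied in \cite{Ho}. It is spanned by
the monomials $H^{i}Y_{\pm}^{j}$, and hence
$\W\otimes_{\C[\h]^{W}}\C[\h]\cong\F$.

A simple module of dimension $n$ contains an eigenvector $v$ of $H$
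killed by $Y_{-}$, so it has a basis $v,Y_{+}v,\dots,Y_{+}^{n-1}v$. Thus
$H$ has a simple spectrum $h,\dots,h+n-1$, and $h-1$, $h+n-1$ are zeros
of $b$. Conversely, two such zeros with no zero among $h,\dots,h+n-2$
give a simple module of dimension $n$.

\subsection{Types $D$ and $E$}

For $\nu\in\h$ let $\Pi^{\nu}$ be the deformed preprojective algebra of
the extended Dynkin diagram. Its modules are representations of the
doubled quiver with $\sum[x,x^{*}]=\lambda$. Here
$\lambda_{i}=\alpha_{i}(\nu)$ for the simple roots $\alpha_{i}$, and
$\lambda\cdot\delta=1$ for the primitive imaginary root $\delta$. Let
$\epsilon_{0}$ be the idempotent of the extending vertex.

\begin{proposition}[\cite{Lo2}, section 3; \cite{CBH}, section 7]
\label{univ}
\ \begin{enumerate}
\item There is a universal quantization $\W$ of $S(\e)$ over
$\C[\h]^{W}$. Every quantization over $Z'$ is isomorphic to
$\W\otimes_{\C[\h]^{W}}Z'$ for a unique filtered homomorphism
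$\C[\h]^{W}\to Z'$. The specializations $\W_{\nu}$, $\nu\in\h$, form the
family $\epsilon_{0}\Pi^{\nu}\epsilon_{0}$.
\item Dimension vectors give a bijection between the finite dimensional
simple $\Pi^{\nu}$-modules and the base, consisting of positive roots,
of the finite root system
$\{n\delta-\alpha\mid\alpha\in\Delta,\ \alpha(\nu)=n\in\mathbb{Z}\}$.
\end{enumerate}
\end{proposition}

The finite dimensional simple $\W_{\nu}$-modules are the nonzero spaces
$\epsilon_{0}S$, with $S$ as in part 2, and $\dim\epsilon_{0}S=n$. A
positive root of the system in part 2 is a sum of at most $|\Delta|$
elements of the base. Together with section \ref{typeA} this gives the
following statement in all types.

\begin{lemma}\label{dims}
The dimension of a finite dimensional simple $\W_{\nu}$-module equals
$\alpha(\nu)$ for some root $\alpha$. If a root has a positive integer
value $n$ at $\nu$, then $\W_{\nu}$ has a simple module of dimension
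between $n/|\Delta|$ and $n$.
\end{lemma}

Consider the following affine functions on $\mathfrak{E}$:
$$
n_{ijk}=1-a_{0i}-a_{1j}-a_{\infty k},\qquad \alpha_{*}=n_{111},\qquad
\alpha_{ij}=a_{ij}-a_{i,j+1}.
$$
Let $\alpha_{*}(a)=n$ be a positive integer, so that $a_{01}=a_{11}=0$
and $a_{\infty1}=1-n$. Then $\F(a)$ preserves the space $\C[t]_{<n}$ of
polynomials of degree less than $n$.

\begin{lemma}\label{generic}
This module is simple for generic $a$ on the hyperplane $\alpha_{*}=n$.
\end{lemma}
\begin{proof}
Simplicity is an open condition, so one point suffices. Take
$a_{ij}=a_{i1}+(j-1)/e_{i}$. Let $\mathcal{N}$ be the pullback of
$\mathcal{O}((n-1)\infty)$ under $\PP\to\PP/\bar\Gamma$. The global
differential operators on $\mathcal{N}$ map onto
$\End H^{0}(\mathcal{N})$. Hence the $\bar\Gamma$-invariant ones act
irreducibly on $H^{0}(\mathcal{N})^{\bar\Gamma}=\C[t]_{<n}$. They
preserve the spaces $t_{i}^{a_{i1}}\C[[t_{i}^{1/e_{i}}]]$ and therefore
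belong to $\F(a)$.
\end{proof}

\begin{proposition}\label{ident}
There is an affine identification $\mathfrak{E}=\h$ under which
$\alpha_{*}$ and the $\alpha_{ij}$ form a base of $\Delta$, with
$\alpha_{*}$ at the branching vertex, and
$\F\cong\W\otimes_{\C[\h]^{W}}\C[\h]$.
\end{proposition}
\begin{proof}
Propositions \ref{flat} and \ref{univ} give a polynomial map
$\psi:\mathfrak{E}\to\h/W$. Put
$Q(a,s)=\prod_{\alpha\in\Delta}(s-\alpha(\nu))$, where $\nu\in\psi(a)$.
A permutation of the exponents at one point does not change $\F(a)$, so
it preserves $\psi$. By Lemmas \ref{dims} and \ref{generic}, the
polynomial $Q(a,n_{ijk}(a))$ vanishes on all hyperplanes
$n_{ijk}=1,2,\dots$. Hence it is zero.

Choose a holomorphic lift $\nu(a)$ of $\psi$ on a small ball. There each
$n_{ijk}$ equals $\beta\circ\nu$ for some root $\beta$. The $\ell$
distinct functions among $n_{i11},n_{1j1},n_{11k}$ are affine
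coordinates on $\mathfrak{E}$. So $\nu$ extends to an affine isomorphism
which lifts $\psi$ everywhere. We use it as the identification. All
$n_{ijk}$ are then roots.

The transposition of $a_{ij}$ and $a_{i,j+1}$ preserves $\psi$ and fixes
a hyperplane, so it is the reflection in a root. It interchanges two
nonproportional roots whose difference is $\alpha_{ij}$. Since $\Delta$
is simply laced, $\alpha_{ij}$ is a root and the transposition is the
reflection in it. The action of the transpositions on $\alpha_{*}$ and
on the $\alpha_{ij}$ shows that these $\ell$ roots have the Dynkin
diagram of $\Delta$. Hence they form a base.
\end{proof}

\begin{proposition}\label{modules}
Let $V$ be a simple $\W_{\nu}$-module of finite dimension $n$. There is
$a\in W\nu$ with $\alpha_{*}(a)=n$ such that $V$ is the $\F(a)$-module
$\C[t]_{<n}$. Moreover, $\alpha_{*}$ is not a sum of two roots with
positive integer values at $a$.
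\end{proposition}
\begin{proof}
Write $V=\epsilon_{0}S$, where $S$ is simple with dimension vector
$n\delta-\alpha$. Choose $w\in W$ with $w\alpha=\alpha_{*}$ and put
$a=w\nu$. The last assertion holds because an element of a base is not a
sum of two positive roots.

The map $\sum[x,x^{*}]$ on representations of the doubled quiver is a
moment map. Since $\End S=\C$, at $S$ it is a submersion to the tuples
of matrices with total trace zero. Hence $V$ belongs to a continuous
family of simple $n$-dimensional $\W_{\nu'}$-modules $V'$, for all
$\nu'$ near $\nu$ with $\alpha(\nu')=n$.

For a dense set of these $\nu'$ no root other than $\pm\alpha$ has an
integer value. Then $V'$ is the only finite dimensional simple module,
so it is isomorphic to the $\F(w\nu')$-module $\C[t]_{<n}$. By
continuity every element of $\W$ has the same trace on $V$ as on the
$\F(a)$-module $\C[t]_{<n}$. Thus these modules have the same
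composition factors. As $V$ is simple, they are isomorphic.
\end{proof}

\section{Generators and relations in $\Diff(M)$}\label{rel}

\begin{theorem}\label{T1}
Let $M$ have complexity one and type $\Delta$. There is a filtered
homomorphism $\phi:\C[\h]^{W}\to Z$ such that
$$
\Diff(M)\cong\W\otimes_{\C[\h]^{W}}Z .
$$
Over $Z$ the algebra $\Diff(M)$ is defined by three generators, of the
orders listed in section \ref{symb}, three commutation relations and one
further relation. The coefficients of these relations are polynomials in
the images under $\phi$ of the basic invariants of $W$, and these
polynomials depend only on $\Delta$.
\end{theorem}
\begin{proof}
In types $D$ and $E$ the isomorphism follows from Proposition
\ref{univ}. Lift the three generators of $S(\e)$ to $\W$. Monomials
forming a basis of $S(\e)$ then give a basis of $\W$ over $\C[\h]^{W}$.
Expand in this basis the three commutators and a lift of the equation of
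the singularity. These four relations reduce any word to the basis, by
induction on its degree. So they define $\W$, and their images under
$\phi$ define $\Diff(M)$.

In type $A$ take a noncentral symmetric operator of order one. It has
the form $\mathrm{i}\eta+\mathrm{const}$ with a real invariant vector
field $\eta$. The flow of $\eta$ lies in the compact group $N_{G}(K)/K$,
so $\eta$ acts semisimply on $\Diff(M)$ and on $R$. Its class in $R_{1}$
is a nonzero vector field on $\PP$ vanishing at the points with
$e_{i}>1$. A field with a double zero would act locally nilpotently and
nontrivially. Hence, after a change of the coordinate $t$, a multiple
$H$ of our operator has the symbol $t\xi$.

Lift $t^{-1}(t\xi)^{p}$ and $t(t\xi)^{q}$ to eigenvectors $Y_{-}$ and
$Y_{+}$ of $\operatorname{ad}H$. The distinct monomials
$H^{i}Y_{\pm}^{j}$ form a basis over $Z$, so the centralizer of $H$ is
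$Z[H]$. Therefore $Y_{-}Y_{+}=b(H)$, where $b\in Z[s]$ is monic of
degree $p+q$ and its coefficient of $s^{p+q-k}$ has order at most $k$.
Cancelling $Y_{+}$ in $Y_{+}Y_{-}Y_{+}=b(H-1)Y_{+}$ gives the last
relation (\ref{gwa}). Adding an element of $Z$ to $H$ removes the
coefficient of $s^{p+q-1}$. The other coefficients define $\phi$.
\end{proof}

\section{The Harish-Chandra isomorphism}\label{HC}

Theorem \ref{T1} determines the exponents only as algebraic functions of
the central character. We shall prove that they are affine functions of
the highest weight. The method is a form of the Jantzen--Zuckerman
translation principle.

\subsection{Radial parts}

By L\"uroth's theorem $\C(X)^{B}=\C(t)$. Choose rational
$B$-eigenfunctions whose weights form a basis of the lattice
$\mathbb{Z}\Lambda$. Let $g^{\chi}$ be the monomial in them of weight
$\chi$. If a differential operator $T$ on $X$ is a $B$-eigenvector of
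weight $\mu\in\Lambda$, then
$$
T(g^{\chi}f)=g^{\chi+\mu}\rho_{\chi}(T)f,\qquad f\in\C(t),
$$
where $\rho_{\chi}(T)\in\C(t)[d/dt]$. It depends polynomially on $\chi$,
with degree at most the order of $T$, so it is defined for all
$\chi\in\as$. For $D\in\Diff(M)$ we have
\begin{equation}\label{comp}
\rho_{\chi}(TD)=\rho_{\chi}(T)\rho_{\chi}(D),\qquad
\rho_{\chi}(DT)=\rho_{\chi+\mu}(D)\rho_{\chi}(T).
\end{equation}

Fix $\mu_{0}$ with $\dim\M_{\mu_{0}}\geqslant2$. Then $\dim\M_{\chi}>N$
on the Zariski dense set $N\mu_{0}+\Lambda$. An element $z\in Z$ of
order at most $N$ acts on such $\M_{\chi}$ as a scalar. A nonzero
ordinary differential operator of order at most $N$ has at most $N$
independent solutions, so $\rho_{\chi}(z)$ equals this scalar. By
density $\rho_{\chi}(z)$ is a scalar for all $\chi$. We obtain the
homomorphism $Z\to\C[\as]$ of \cite{Kn94}. Denote by $\Diff_{\chi}$ the
quotient of $\Diff(M)$ by the corresponding central character; its
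graded algebra is $R$.

\begin{lemma}\label{inj}
Every nonzero two-sided ideal of $\Diff_{\chi}$ has finite codimension.
If $\rho_{\chi}(\Diff(M))$ is not commutative, then $\rho_{\chi}$ is
injective on $\Diff_{\chi}$. This holds for all $\chi$ in a nonempty
Zariski open set $\Omega\subset\as$.
\end{lemma}
\begin{proof}
The symbols of a nonzero ideal form a nonzero Poisson ideal of $R$. By
Lemma \ref{nondeg} it has no zeros outside the vertex. If $\rho_{\chi}$
is not injective, its image is thus a finite dimensional domain, that
is, $\C$. Finally, noncommutativity of the image is an open condition,
and it holds at $\mu_{0}$.
\end{proof}

\subsection{Translation of modules}

\begin{lemma}\label{transl}
Let $\chi_{0}\in\Omega$ and $\mu\in\Lambda$. There is a constant $C$
with the following property. If $\chi=\chi_{0}+\tau\mu$ with $|\tau|>C$,
and $\Diff_{\chi}$ has a simple module of finite dimension $n>C$, then
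$\Diff_{\chi+\mu}$ has a simple module of dimension between $n/C$ and
$Cn$.
\end{lemma}
\begin{proof}
Let $\A$ and $\A'$ be the algebras $\Diff(M)\otimes_{Z}\C[\tau]$ formed
along the lines $\chi_{0}+\tau\mu$ and $\chi_{0}+(\tau+1)\mu$. They are
Noetherian and free over $\C[\tau]$. By Lemma \ref{inj}, $\A$ embeds in
the domain $\C(t)[d/dt][\tau]$.

Consider the differential operators $T$ on $X$ that are
$B$-eigenvectors of weight $\mu$. Their symbols form a module of
covariants, which is finitely generated over $P$. So these operators
form a finitely generated module over $\Diff(M)$ on either side. Let
$\B$ be the $\C[\tau]$-span of their radial parts
$\rho_{\chi_{0}+\tau\mu}(T)$. By (\ref{comp}) it is an
$(\A',\A)$-bimodule, generated on each side by some number $N$ of
elements. It is nonzero, since $T$ may be the multiplication by an
element of $\M_{\mu}$.

As a right $\A$-module $\B$ is finitely generated and torsion free, so
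it embeds in a free module. The images of all homomorphisms $\B\to\A$ of
right modules therefore span a nonzero two-sided ideal $J$. The argument
of Lemma \ref{inj} over the field $\C(\tau)$ shows that $\A/J$ becomes
finite dimensional over this field. Since the algebra $\A$ is finitely
generated, the dimensions of the specializations of $\A/J$ are bounded
outside a finite set of values of $\tau$.

Let $V$ be the given simple module. For large $|\tau|$ and $n$ we get
$JV\ne0$, and hence $\B\otimes_{\A}V\neq0$. This is a
$\Diff_{\chi+\mu}$-module of dimension at most $Nn$. Let $V'$ be a
simple quotient of it. By adjunction $V$ embeds in $\Hom_{\A'}(\B,V')$,
so $n\leqslant N\dim V'$.
\end{proof}

\begin{theorem}\label{T2}
Let $M$ have complexity one. There is an affine map $\nu:\as\to\h$ such
that, for $I\in\C[\h]^{W}$, the operator $\phi(I)$ acts on $\M_{\chi}$
as the scalar $I(\nu(\chi))$. Consequently there are exponents
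$a_{ij}(\chi)$, affine in $\chi$, and an isomorphism of
$\C[\as]$-algebras
$$
\Diff(M)\otimes_{Z}\C[\as]\cong\F(a(\chi)).
$$
\end{theorem}
\begin{proof}
The homomorphisms $\C[\h]^{W}\to Z\to\C[\as]$ define a map $\as\to\h/W$.
Put $Q(\chi,s)=\prod_{\alpha\in\Delta}(s-\alpha(\nu))$, where $\nu$ lies
over the image of $\chi$. Both homomorphisms are filtered, so the zeros
of $Q(\chi,\cdot)$ are $O(1+|\chi|)$.

Restrict $Q$ to a line $\chi_{0}+\tau\mu$ with $\chi_{0}\in\Omega$ and
$\mu\in\Lambda$. Suppose that it has a large positive integer zero $n$
at $\tau$. Then $|\tau|$ is large. By Lemmas \ref{dims} and
\ref{transl}, it has at $\tau+1$ an integer zero between $n/C'$ and
$C'n$, for a constant $C'$. Lemma \ref{alg} of the appendix shows that
all its zeros are affine functions of $\tau$.

Now choose a holomorphic lift $\nu(\chi)$ on a small ball in $\Omega$.
We have proved that $\partial_{\mu}^{2}\nu=0$ for all $\mu\in\Lambda$.
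Since $\Lambda$ is Zariski dense, $\nu$ is affine, and so it is a lift
on all of $\as$. The isomorphism follows from Theorem \ref{T1}, section
\ref{typeA} and Proposition \ref{ident}.
\end{proof}

\section{Multiplicities and the missing label}\label{label}

Symmetric noncentral operators of order $d$ exist, since every operator
is a combination of two symmetric ones of no greater order.

\begin{theorem}\label{T3}
Let $M$ have complexity one, and let $L\in\Diff(M)$ be any symmetric
noncentral operator of the least order $d\in\{1,2,3,4,6\}$. Let
$\chi\in\Lambda$ and $n=\dim\M_{\chi}$.
\begin{enumerate}
\item There is a root $\alpha\in\Delta$ with $n=\alpha(\nu(\chi))$.
\item In types $D$ and $E$ there are a basis $v_{0},\dots,v_{n-1}$ of
$\M_{\chi}$, roots $\gamma_{1}=\alpha,\gamma_{2},\dots,\gamma_{d}$ and
$\kappa\ne0$ such that
$$
Lv_{m}=\kappa\prod_{k=1}^{d}\bigl(m+1-\gamma_{k}(\nu(\chi))\bigr)
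\,v_{m+1}+\cdots.
$$
The omitted terms involve only $v_{m}$, $v_{m-1}$ and, in type $E_{8}$,
$v_{m-2}$.
\item The spectrum of $L$ on $\M_{\chi}$ is simple. Thus every joint
eigenspace of $L$ and the Casimir operators in $L^{2}(M)$ is an
irreducible representation of $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
The module $\M_{\chi}$ is simple, so part 1 follows from Lemma
\ref{dims} and Theorem \ref{T2}. In type $A$ the proof of Theorem
\ref{T1} may be started with $L$, and part 3 follows from section
\ref{typeA}.

In the other types we use Proposition \ref{modules} to regard $L$ as an
element of $\F(a)$ acting on $\C[t]_{<n}$, where $a=w\nu(\chi)$,
$w\in W$. Put $v_{m}=t^{m}$. We evaluate roots at $a$; applying $w^{-1}$
to them gives the statement at $\nu(\chi)$.

By (\ref{deg}), $\deg\LL_{d}=0$ except in type $D_{4}$. So the symbol of
$L$ has no zeros as a section of $\LL_{d}$. In type $D_{4}$ it has one
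zero. In that case we first permute the three points so that this zero
is not $\infty$, which acts on $\h$ by an automorphism of $\Delta$.

In all cases $\lfloor d/e_{\infty}\rfloor=1$. Hence the expansion of $L$
at $\infty$ starts with $t_{\infty}^{-1}b_{1}(\theta_{\infty})$, where
$b_{1}$ has degree $d$ and is divisible by $p_{\infty}$. Let
$a_{\infty1},\dots,a_{\infty d}$ be its zeros. The coefficient of
$t^{m+1}$ in $Lt^{m}$ is
$$
b_{1}(-m)=\kappa\prod_{k=1}^{d}(m+1-\gamma_{k}),\qquad
\gamma_{k}=1-a_{\infty k}.
$$
At the point $0$ the operator lowers degrees by at most
$\lfloor d/e_{0}\rfloor$. This number is $2$ in type $E_{8}$ and $1$
otherwise.

For $k\leqslant e_{\infty}$ the function
$\gamma_{k}=\alpha_{*}+\alpha_{\infty1}+\dots+\alpha_{\infty,k-1}$ is a
root. Only in type $E_{8}$ is there a further zero $a_{\infty6}$. There
$L$ is a Fuchsian operator of order $6$, with no singularities outside
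$0,1,\infty$. Its exponents are $a_{0j},a_{0j}+1$ at $0$ and
$a_{1j},a_{1j}+1,a_{1j}+2$ at $1$. By the Fuchs relation the sum of all
its exponents is $15$. This gives
$$
a_{\infty6}-a_{\infty5}=6\alpha_{*}+3\alpha_{11}+4\alpha_{01}
+2\alpha_{02}+5\alpha_{\infty1}+4\alpha_{\infty2}+3\alpha_{\infty3}
+2\alpha_{\infty4},
$$
which is the highest root $\vartheta$. Its Cartan integer with
$\alpha_{\infty4}$ is $1$, and it is orthogonal to the other simple
roots. So $\gamma_{6}=\gamma_{5}-\vartheta$ is a root. This proves part
2.

For $k\geqslant2$ the Cartan integer of $\gamma_{k}$ with $\alpha_{*}$
is $1$, so $\alpha_{*}-\gamma_{k}$ is a root. By the last assertion of
Proposition \ref{modules}, $\gamma_{k}(a)\notin\{1,\dots,n-1\}$. Also
$\gamma_{1}(a)=n$. Therefore $b_{1}(-m)\ne0$ for
$0\leqslant m\leqslant n-2$, and $v_{0}$ is a cyclic vector for $L$.
Being symmetric, $L$ is diagonalizable on $\M_{\chi}$. Hence its
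spectrum is simple.
\end{proof}

\section{Examples}\label{ex}

\subsection{Chains of groups}

Let $K$ be a proper connected subgroup of a simple group $G'$, and let
$M=(G'\times K)/K$. Then $\Diff(M)\cong U(\g')^{K}$, and its centre is
generated by the Casimir operators of $G'$ and $K$ \cite{Kn94}. By
\cite{AP},
$$
2c=\dim G'-\rk G'-\dim K-\rk K .
$$
If $d\geqslant3$, the number $d$ alone determines the type. Write an
element of $\g'$ as $A+v$, with $A\in\mathfrak{k}$ and
$v\perp\mathfrak{k}$. The following chains have $c=1$ and irreducible
isotropy representations, and all their invariants of degree at most two
come from Casimir operators. The last two have no cubic invariants.
\begin{center}
\begin{tabular}{l|c|c}
chain&lowest invariant outside $\gr Z$&type\\ \hline
$\SU(3)\supset\SO(3)$&$\Tr A^{2}v$&$E_{6}$\\
$G_{2}\supset\SU(3)$&$v^{*}Av$,\ \ $v\in\C^{3}$&$E_{6}$\\
$\SO(7)\supset G_{2}$&$|[A,v]|^{2}$&$E_{7}$\\
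$\Sp(3)\supset\Sp(2)\times\Sp(1)$&$|[A,v]|^{2}$&$E_{7}$
\end{tabular}
\end{center}

\subsection{Calculation of the exponents}

We do not claim in general that the isomorphism of Theorem \ref{T2} is
given by radial parts. In the following situation it is, and the
exponents can be read from a three-term relation. For such relations in
complexity one see \cite{Pa92}, \cite{AP}.

\begin{proposition}\label{explicit}
Let $f_{is}$, $i=0,1,\infty$, be $B$-eigenfunctions whose divisors are
distinct and prime. Suppose that the products
$F_{i}=\prod_{s}f_{is}^{m_{is}}$ lie in a space $\M_{\mu}$ of dimension
two, that $F_{0}+F_{1}=F_{\infty}$, and that $\sum_{s}m_{is}=e_{i}$ is
the triple of $M$. Put $t=F_{0}/F_{\infty}$. Then the radial part taken
with respect to $\prod f_{is}^{k_{is}}$, of weight $\chi$, is an
isomorphism $\Diff_{\chi}\to\F(a)$, where the exponents at $i$ are
$$
(l-k_{is})/m_{is},\qquad 0\leqslant l<m_{is}.
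$$
\end{proposition}
\begin{proof}
The degree of $\C(X)^{B}$ over $\C(t)$ is one. Otherwise there would be
at least three independent $B$-invariant functions with poles bounded by
those of $t$, and their products with $F_{\infty}$ would lie in
$\M_{\mu}$.

Invariant operators preserve germs of holomorphic functions. Let
$u\neq0,1,\infty$. The function $F_{0}-uF_{\infty}$ has zeros, since
otherwise $\mu$ would be a character of $G$ and $F_{0}$ would have no
zeros either. At a generic zero all $f_{is}$ are nonzero. Hence radial
parts are regular at $t=u$.

At a generic zero of $f_{is}$ the function $t_{i}^{x}\prod f^{k}$ is
holomorphic exactly when $k_{is}+m_{is}x$ is a nonnegative integer. For
generic $k$ this proves (\ref{cond}), and by continuity (\ref{cond})
holds for all $k$.

We get filtered homomorphisms $\Diff_{\chi}\to\F(a)$. The induced map of
symbols $R\to S(\e)$ does not depend on $k$. For $\chi=\mu$ the
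homomorphism is injective by Lemma \ref{inj}. The two filtrations have
terms of equal dimension, so it is bijective on each term. Hence the map
of symbols is bijective, and the assertion follows for all $k$.
\end{proof}

{\it The chain $\SU(3)\supset\SO(3)$.} Here the eigenfunctions are the
$\SO(3)$-invariant polynomials in $x,y,z\in\C^{3}$, taken modulo
$(x,y)=(z,z)=0$. Their degrees $k,l,j$ are the highest weight $(k,l)$
and the spin $j$. The spin $2$ occurs twice in the representation
$(2,2)$, and
$$
(x,x)(y,z)^{2}+\det(x,y,z)^{2}=-(y,y)(x,z)^{2}.
$$
Using the monomial $\det(x,y,z)^{j}(x,x)^{(k-j)/2}(y,y)^{(l-j)/2}$ we
get
$$
a_{0}=\Bigl\{0,\tfrac12,\tfrac{j-k}{2}\Bigr\},\qquad
a_{1}=\Bigl\{-\tfrac{j}{2},\tfrac{1-j}{2}\Bigr\},\qquad
a_{\infty}=\Bigl\{0,\tfrac12,\tfrac{j-l}{2}\Bigr\}.
$$

{\it The Berger space $\Sp(2)/\SU(2)=\SO(5)/\SO(3)$.} Here $P$ is the
algebra of invariants of a binary sextic, with generators of degrees
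$2,4,6,10,15$. We have $r=2$ and $c=1$, and the generators of degrees
$2$ and $4$ come from Casimir operators. So $d=6$ and the type is
$E_{8}$.

Put $[m]=(q^{m}-q^{-m})/(q-q^{-1})$. By Weyl's formula the
representation $(k,l)$ of $\Sp(2)$ has on $\SU(2)$ the character
$$
[k+1][l+1][k+l+2][k+2l+3]\big/\bigl([2][3]\bigr).
$$
It gives multiplicity one for the weights $(4,0)$, $(0,3)$, $(4,2)$,
$(6,3)$ and multiplicity two for $(12,6)$. It gives multiplicity zero
for odd $k$, for $(0,1)$, $(0,2)$, $(6,0)$, and for $(2,l)$ with
$l\leqslant3$. Hence the eigenfunctions $f_{1},\dots,f_{4}$ of the first
four weights are prime in the factorial ring $\C[X]$. After rescaling
they satisfy $f_{3}^{3}+f_{4}^{2}=f_{1}^{3}f_{2}^{2}$. Proposition
\ref{explicit}, applied to $f_{1}^{k/4}f_{2}^{l/3}$, yields
$$
a_{0}=\Bigl\{0,\tfrac13,\tfrac23\Bigr\},\qquad
a_{1}=\Bigl\{0,\tfrac12\Bigr\},\qquad
a_{\infty}=\Bigl\{-\tfrac{k}{12},\tfrac{4-k}{12},\tfrac{8-k}{12},
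-\tfrac{l}{6},\tfrac{3-l}{6}\Bigr\}.
$$

\section{Connection with the two-body problem}\label{two}

The unit sphere bundle $\SO(n+1)/\SO(n-1)$ over $\mathbf{S}^{n}$,
$n\geqslant3$, has complexity one. Let $D_{0},\dots,D_{3}$ be the
invariant operators introduced for it in \cite{Sh}, and put
$$
H=\frac{D_{0}}{2\mathrm{i}},\qquad
Y_{\pm}=\frac{D_{1}-D_{2}}{4}\pm\frac{\mathrm{i}}{2}D_{3}.
$$
The relations computed there take the form (\ref{gwa}) with
$$
b(s)=\bigl(s+\tfrac12\bigr)^{4}
+\tfrac14\bigl(2D^{*}-2-(n-1)(n-3)\bigr)\bigl(s+\tfrac12\bigr)^{2}+D',
$$
where $D^{*}=D_{0}^{2}+D_{1}+D_{2}$ and $D'$ are central. So this
algebra is the case $A_{3}$ of Theorem \ref{T1}. The two-body
Hamiltonian on $\mathbf{S}^{n}$ contains $Y_{\pm}$ linearly. On each
$\M_{\chi}$ it is therefore a tridiagonal system of radial equations,
whose size is a difference of two zeros of $b$. The unit sphere bundles
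over the complex, quaternion and Cayley projective spaces, other than
the projective lines, have greater complexity and are not covered by our
theorems.

\appendix
\section{A lemma on algebraic functions}

\begin{lemma}\label{alg}
Let $Q(\tau,s)$ be a polynomial, monic of degree $N$ in $s$, whose zeros
are $O(1+|\tau|)$. Suppose that there is a constant $C$ such that,
whenever $Q(\tau,n)=0$ for an integer $n>C$, one has $Q(\tau+1,n')=0$
for an integer $n'$ between $n/C$ and $Cn$. Then all zeros of $Q$ are
affine functions of $\tau$.
\end{lemma}
\begin{proof}
We use the following observation twice. Let $f(x)=O(|x|)$ be a branch of
an algebraic function in a sector at infinity, and let $h\neq0$. Suppose
that $f(x+h)-f(x)$ lies in a closed discrete set along a sequence
$x\to\infty$. Then $f$ is affine. Indeed, the Puiseux expansion shows
that the difference has a finite limit. It equals this limit infinitely
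often, so it is constant. Thus $f'$ is algebraic and periodic, hence
constant.

Take an irreducible factor of $Q$ that depends on $\tau$. It has an
unbounded zero. Inverting it, we get an algebraic function $\tau(n)$
such that the factor vanishes at $(\tau(n),n)$ and $\tau(n)\to\infty$ in
a fixed direction as $n\to+\infty$. In a sector around this direction
the zeros $s_{1},\dots,s_{N}$ of $Q$ are single valued.

Let $n$ be a large integer. For each $k=0,\dots,N$ some
$s_{j}(\tau(n)+k)$ is an integer between $C^{-N}n$ and $C^{N}n$. Two of
these $N+1$ indices $j$ coincide, say for $k<l$. If the triple $(j,k,l)$
occurs for infinitely many $n$, the observation shows that $s_{j}$ is
affine. It is not constant, since its values tend to infinity. Every
large $n$ has such a triple. It follows that $\tau(n)=O(n)$, and that
for large integers $n$ the numbers $\tau(n)$ lie in finitely many
arithmetic progressions, say in $N'$ of them.

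Among any $N'+1$ consecutive values of $n$, two give the same
progression. So for some $h$ with $1\leqslant h\leqslant N'$ the
difference $\tau(n+h)-\tau(n)$ lies in a closed discrete set for
infinitely many $n$. By the observation $\tau(n)$ is affine. Hence the
chosen factor is linear.
\end{proof}

\end{document}
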